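\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CR}{\mathsf{CR}}
\newcommand{\NPR}{\mathsf{NPR}}
\newcommand{\seq}{\mathbin{;}}
\newcommand{\bang}{\mathord{!}}
\newcommand{\cobang}{\mathord{?}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathit{id}}
\newcommand{\lend}{\mathord{\triangleright}}
\newcommand{\rend}{\mathord{\triangleleft}}
\newcommand{\diag}[1]{\langle #1\rangle}

\title{Finite axiomatisations of the calculus of relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monk proved in 1964 that the calculus of relations has no finite axiomatisation. One proposed remedy is to add logical, that is permutation-invariant, operations; whether this can succeed is a long-standing form of the finitization problem of algebraic logic. Another is the monoidal calculus of neo-Peircean relations, for which Bonchi, Di Giorgio, Haydon and Soboci\'nski gave a complete system of axiom schemes ranging over all arities.

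We sharpen their theorem: for terms of width $k$, finitely many axioms of width at most $2k$ are complete modulo the laws of symmetric monoidal categories, and axioms of width at least $k$ are necessary. We then show that the monoidal laws cannot be traded for finitely many axioms. In no calculus of finitary relations with permutation-invariant operations does a finite set of sound axioms prove all valid equations of the calculus of relations. This settles the permutation-invariant finitization problem negatively, for relation algebras and for cylindric algebras of every finite dimension $n\geq3$. The proof hides the run of a Turing machine in an $\omega$-categorical structure.
\end{abstract}

\section{Introduction}

The calculus of relations ($\CR$) originates with De Morgan and Peirce and owes its modern form to Tarski~\cite{Tar41}. Its expressions denote binary relations and its proofs are chains of equalities. Monk~\cite{Mon64} showed that no finite set of laws proves all its valid equations. It is natural to ask whether a \emph{larger} calculus can do better.

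Bonchi, Di Giorgio, Haydon and Soboci\'nski~\cite{BDHS26} answer with the calculus of neo-Peircean relations ($\NPR$), a language of string diagrams for relations of all finite arities. Their main theorem states that the laws of first-order bicategories are complete for it. These laws are schemes. There is, for instance, one copy of linear distributivity for each choice of arities, and the theorem does not limit the copies that a proof may need. The system is thus infinite even if one sets aside the laws of symmetric monoidal categories, which diagrams leave implicit.

In this paper we determine how much of this infinity can be removed. The \emph{width} of a term is the largest number of input or output wires of a subterm.
\begin{enumerate}
\item For terms of width at most $k$, finitely many axioms of width at most $2k$ are complete, modulo the laws of one symmetric monoidal structure. In particular, $\CR$ is finitely axiomatised modulo these laws. The bound is optimal up to the factor $2$ (Theorem~\ref{thm:finite}).
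\item An outright finite system does not exist, in $\NPR$ or in any other calculus of finitary relations with permutation-invariant operations, even if completeness is required only for $\CR$ (Theorem~\ref{thm:nogo}).
\item The width of the diagrams needed to prove an equation of $\CR$ is not bounded by any computable function of its size (Corollary~\ref{cor:width}).
\end{enumerate}

\paragraph{The finitization problem}
The search for a finitely axiomatised algebra of relations goes back to Monk~\cite{Mon70} and to Henkin and Monk~\cite[Problem~1]{HM74}. Tarski and Givant~\cite[\S3.5]{TG87} ask that the operations be \emph{logical}, namely invariant under permutations of the domain; see~\cite{Nem91,Mad23} for the history. Some restriction is needed, since pairing projections, which are not invariant, force representability~\cite[8.4(iii)]{TG87}. There are also positive solutions that use relations of infinite arity~\cite{SG97,Sai00}.

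For finite arity, Bir\'o~\cite{Bir92} proved that adding \emph{first-order definable} operations never yields a finite axiomatisation. Arbitrary logical operations include transitive closure, cardinality tests and operations that are not definable at all. For these, partial results appear in~\cite{MNS97}. The survey~\cite{SA13} records the problem as open, and reports the belief that the answer is negative or perhaps independent of set theory. We know of no later solution. Theorem~\ref{thm:nogo} gives the negative answer.

\paragraph{Invariant relations}
We use one classical fact about logical operations (see~\cite{Jon91}): they preserve invariance under any group of permutations. For example, the binary relations on $\mathbb Q$ invariant under all order automorphisms are the eight unions of $<$, $=$ and $>$. Every logical operation on binary relations maps these eight to themselves. More generally, a permutation group is \emph{oligomorphic} if it has finitely many orbits on $n$-tuples for each $n$. Its invariant relations then form a \emph{finite} model of any finite set of sound axioms, and finite models can be enumerated. It therefore suffices to associate with each Turing machine an equation that is valid if the machine halts, and has a counterexample with oligomorphic symmetry if it does not.

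\paragraph{A taste of the construction}
The usual encodings of computations have no such symmetry, since the distance between two tape cells is an invariant of the pair. We attach a datum to each cell and record a link between every two data. Any $m$ points then cut off only a bounded part of a configuration, however long the tape is. Our model is generic subject to \emph{omitting} the configurations of the run, so an $m$-tuple carries only boundedly much information about them.

\paragraph{Synopsis}
In \S\ref{sec:calculi} we recall the two calculi and state the main theorems. Completeness at bounded width is proved in \S\ref{sec:complete}. We encode machines in \S\ref{sec:words} and build the symmetric models in \S\ref{sec:models}. In \S\ref{sec:back} we return to $\CR$ and the finitization problem. Sections~\ref{sec:words} and~\ref{sec:models} are independent of \S\ref{sec:complete}.

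\section{Binary and Neo-Peircean Relations}\label{sec:calculi}

The expressions of $\CR$ are generated by
\[
E ::= R \mid \id \mid E\seq E \mid E^\dagger \mid \overline E \mid E\cap E \mid E\cup E \mid \top \mid \bot .
\]
An interpretation consists of a set and a binary relation on it for each symbol $R$. The operations are identity, composition, converse and the Boolean ones. An equation is \emph{valid} if it holds in all interpretations.

\paragraph{Syntax and semantics}
We present $\NPR$~\cite[\S3]{BDHS26} in term notation. Fix a set $\Sigma$ of typed generators $R\colon n\to m$. Given a set $X$, possibly empty, and a relation $\rho(R)\subseteq X^n\times X^m$ for each generator, a term of type $n\to m$ denotes a subset of $X^n\times X^m$.

The \emph{white atoms} are the generators and the \emph{white constants}. The latter are the identities $1_0\colon0\to0$ and $1_1\colon1\to1$, the swap $\sigma\colon2\to2$, the diagonal $\Delta\colon1\to2$, the total relation $\bang\colon1\to0$, and the converses $\nabla\colon2\to1$ and $\cobang\colon0\to1$ of the last two. Each white atom $g\colon n\to m$ has a \emph{black atom} $g^\perp\colon m\to n$, denoting the complement of its converse. Terms are built from atoms by two white operations (left) and two black ones (right):
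\begin{align*}
a\seq b&=\{(x,z)\mid\exists y.\ x\,a\,y\wedge y\,b\,z\}, &
a\bullet b&=\{(x,z)\mid\forall y.\ x\,a\,y\vee y\,b\,z\},\\
a\otimes b&=\{(xx',yy')\mid x\,a\,y\wedge x'\,b\,y'\}, &
a\boxtimes b&=\{(xx',yy')\mid x\,a\,y\vee x'\,b\,y'\}.
\end{align*}
We write $c\leqq d$ if $c$ is included in $d$ under every interpretation. The rules $(a\seq b)^\perp=b^\perp\bullet a^\perp$ and $(a\otimes b)^\perp=a^\perp\boxtimes b^\perp$ extend $(\cdot)^\perp$ to an involution on terms. The term $a^\perp$ always denotes the complement of the converse of $a$.

Let $1_n,\Delta_n,\bang_n,\nabla_n,\cobang_n$ be the usual $n$-wire versions of the white constants, and put
\[
0_n=1_n^\perp,\qquad \eta_n=\cobang_n\seq\Delta_n,\qquad \varepsilon_n=\nabla_n\seq\bang_n,\qquad \tr(z)=\eta_n\seq(z\otimes1_n)\seq\varepsilon_n
\]
for $z\colon n\to n$. Thus $0_n$ is inequality of $n$-tuples, $0_0$ is falsity, and $\tr(z)$ says that $z$ meets the diagonal.

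\paragraph{Width}
A term has \emph{width at most $k$} if each of its subterms has type $n\to m$ with $n,m\leq k$. The involution preserves width, and $\eta_n,\varepsilon_n$ have width $2n$. An \emph{axiom} is an inequality between terms that may contain variables of fixed types; an equation counts as two inequalities. It is \emph{sound} if it holds for all relations. In the width of an axiom, variables count as atoms. Its instances are obtained by substituting arbitrary terms of the right types.

\paragraph{Axioms}
The \emph{white structural laws} say that $\seq$, $\otimes$, the $1_n$ and $\sigma$ form a strict symmetric monoidal category. The \emph{black structural laws} say the same of their duals. Consider the following sound axioms, at all types.
\begin{itemize}
\item[(C1)] $(\Delta,\bang)$ is a commutative comonoid, $(\nabla,\cobang)$ is a commutative monoid, $\Delta\seq\nabla=1_1$, and $(\Delta\otimes1_1)\seq(1_1\otimes\nabla)=(1_1\otimes\Delta)\seq(\nabla\otimes1_1)$.
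\item[(C2)] $\nabla\seq\Delta\leq1_2$, \quad $\cobang\seq\bang\leq1_0$, \quad $1_1\leq\bang\seq\cobang$.
\item[(C3)] $x\seq\Delta_m\leq\Delta_n\seq(x\otimes x)$, \quad $x\seq\bang_m\leq\bang_n$.
\item[(L1)] $x\bullet(y\bullet z)=(x\bullet y)\bullet z$, \quad $0_n\bullet x=x=x\bullet0_m$, \quad $0_n\boxtimes0_m=0_{n+m}$.
\item[(L2)] $x\seq(y\bullet z)\leq(x\seq y)\bullet z$, \quad $(x\bullet y)\seq z\leq x\bullet(y\seq z)$.
\item[(L3)] $(x\bullet y)\otimes(z\bullet t)$ is below both $(x\otimes z)\bullet(y\boxtimes t)$ and $(x\boxtimes z)\bullet(y\otimes t)$;\\
$(x\seq y)\boxtimes(z\seq t)$ is above both $(x\boxtimes z)\seq(y\otimes t)$ and $(x\otimes z)\seq(y\boxtimes t)$.
\item[(L4)] $1_n\leq g\bullet g^\perp$ and $g^\perp\seq g\leq0_m$, for each white or black atom $g\colon n\to m$.
\item[(Z)] $\eta_n\seq(0_n\otimes1_n)=\varepsilon_n^\perp$.
\end{itemize}
Let $\mathbb A_k$ consist of those of width at most $2k$. This set is finite, apart from at most four axioms (L4) for each generator. Let $\lesssim_k$ be the least preorder on terms that is compatible with the four operations and contains the white structural laws and the instances of $\mathbb A_k$. Our first main result is:

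\begin{thm}\label{thm:finite}
Let $k\geq2$.
\begin{enumerate}
\item For all terms $c,d\colon n\to m$ of width at most $k$, $c\leqq d$ iff $c\lesssim_kd$.
\item Every set of sound axioms that is complete for terms of width at most $k$, even modulo both the white and the black structural laws, contains an axiom of width at least $k$.
\end{enumerate}
\end{thm}

\begin{rem}
Part (1) implies the completeness theorem of~\cite{BDHS26}. All our axioms except (Z) are axioms there, or follow at once from the structural laws. For (Z), recall from~\cite[\S6]{BDHS26} that homsets are Boolean algebras, in which the complement of $1_n$ is $0_n$ and that of $\eta_n$ is $\varepsilon_n^\perp$. The map $z\mapsto\eta_n\seq(z\otimes1_n)$ is an order isomorphism sending $1_n$ to $\eta_n$, and it therefore sends $0_n$ to $\varepsilon_n^\perp$. We do not assume the laws of cocartesian bicategories or the linear Frobenius laws.
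\end{rem}

\paragraph{Logical calculi}
The system $\lesssim_k$ still contains infinitely many structural laws. One would like to remove them too, if necessary by adding new operations.

\begin{defi}
A \emph{logical calculus} on a countably infinite set $X$ is an algebra with finitely many sorts and finitely many finitary operations, such that each sort is $\mathcal P(X^n)$ for some $n\in\mathbb N$ and each operation commutes with all permutations of $X$. It \emph{extends} $\CR$ if one sort is $\mathcal P(X^2)$ and carries the operations of $\CR$. A sentence in its language, which may use $=$ and the inclusion order $\leq$ on each sort, is \emph{sound} if it holds in this algebra.
\end{defi}

A calculus defined on all sets yields one in this sense by restriction. Finiteness of the signature costs nothing, as finitely many axioms mention finitely many symbols. Our second main result is:

\begin{thm}\label{thm:nogo}
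Let $\Gamma$ be a finite set of sound universal sentences in a logical calculus extending $\CR$. Then some valid equation of $\CR$ fails in a finite model of $\Gamma$. In particular, it is not derivable from $\Gamma$.
\end{thm}

Universal sentences include equations, inequalities, and inference rules with finitely many such premises.

\section{Completeness at Bounded Width}\label{sec:complete}

Fix $k\geq2$ and write $\lesssim$ for $\lesssim_k$, and $\cong$ for the associated equivalence. We first show that inclusion can be tested by refuting a closed term. We then extract a countermodel from any closed term that cannot be refuted.

\subsection{White reasoning and refutation}

We use two results of Bonchi, Seeber and Soboci\'nski~\cite{BSS18} on terms built from white atoms by white operations. Such terms express exactly the conjunctive queries with equality. An inclusion between them holds in all interpretations iff it follows from the laws of cartesian bicategories~\cite{CW87}, that is, from the white structural laws and (C1)--(C3) at all types and numbers of wires.

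A \emph{box} is a generator, a black atom, or a term whose outermost operation is black. Every term is built from boxes and white constants by white operations. Write $s\preceq t$ if $s\leqq t$ holds when the boxes are treated as independent generators, and $s\approx t$ if both $s\preceq t$ and $t\preceq s$.

\begin{lem}\label{lem:white}
If all boxes of $s$ and $t$ have width at most $k$ and $s\preceq t$, then $s\lesssim t$.
\end{lem}
\begin{proof}
The $n$-wire versions of (C1) and (C2) follow from the one-wire versions and the structural laws. The inequalities (C3) hold for white constants and for the boxes in question, by $\mathbb A_k$. They pass from $x$ and $y$ to $x\seq y$ and $x\otimes y$ by the structural laws. Hence the terms built from these boxes form a cartesian bicategory, and~\cite{BSS18} applies.
\end{proof}

The next lemma is the induction of~\cite[\S5.1]{BDHS26}, with attention paid to width.

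\begin{lem}\label{lem:adj}
If $a\colon n\to m$ has width at most $2k$, then $1_n\lesssim a\bullet a^\perp$ and $a^\perp\seq a\lesssim0_m$.
\end{lem}
\begin{proof}
For atoms this is (L4). For the two compositions, (L1), (L2) and the induction hypothesis give
\begin{align*}
1&\lesssim(a\seq(b\bullet b^\perp))\bullet a^\perp\lesssim(a\seq b)\bullet(b^\perp\bullet a^\perp), &
(b^\perp\bullet a^\perp)\seq a\seq b&\lesssim(b^\perp\bullet(a^\perp\seq a))\seq b\lesssim0,\\
1&\lesssim a\bullet((b\bullet b^\perp)\seq a^\perp)\lesssim(a\bullet b)\bullet(b^\perp\seq a^\perp), &
b^\perp\seq a^\perp\seq(a\bullet b)&\lesssim b^\perp\seq((a^\perp\seq a)\bullet b)\lesssim0.
\end{align*}
For the two products, $1\lesssim(a\bullet a^\perp)\otimes(b\bullet b^\perp)$ and $(a^\perp\seq a)\boxtimes(b^\perp\seq b)\lesssim0\boxtimes0\cong0$, and (L3) yields the four required inequalities. Each axiom used has width at most that of the term under consideration.
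\end{proof}

\begin{lem}[Refutation]\label{lem:refute}
Let $a\colon n\to m$ have width at most $k$, and let $x\colon m\to n$ be a term of any width. Then $x\lesssim a^\perp$ iff $\tr(x\seq a)\lesssim0_0$.
\end{lem}
\begin{proof}
If $b\colon p\to q$ has width at most $2k$ and $y\colon q\to p$ is arbitrary, then
\begin{equation}\label{eq:res}
y\lesssim b^\perp\quad\text{iff}\quad y\seq b\lesssim0_q.
\end{equation}
The forward direction is Lemma~\ref{lem:adj}. Conversely,
$y\lesssim y\seq(b\bullet b^\perp)\lesssim(y\seq b)\bullet b^\perp\lesssim0_q\bullet b^\perp\cong b^\perp$.
Only the type of $y$ matters for this use of (L2).

By the structural laws and the yanking equation $(\eta_m\otimes1_m)\seq(1_m\otimes\varepsilon_m)\cong1_m$, the monotone map $z\mapsto\eta_m\seq(z\otimes1_m)$ has a monotone left inverse, namely $y\mapsto(y\otimes1_m)\seq(1_m\otimes\varepsilon_m)$. Applying in turn \eqref{eq:res} for $a$, this observation together with (Z), and \eqref{eq:res} for $\varepsilon_m$, we get
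\[
x\lesssim a^\perp\iff x\seq a\lesssim0_m\iff\eta_m\seq((x\seq a)\otimes1_m)\lesssim\varepsilon_m^\perp\iff\tr(x\seq a)\lesssim0_0.\qedhere
\]
\end{proof}

\subsection{Networks}

The argument below adapts the step-by-step construction of representations due to Lyndon and to Hirsch and Hodkinson; see~\cite{HH02}. Fix $c,d$ of width at most $k$. Let $S$ consist of $1_1$, the subterms of $c$ and $d$, and the duals of all these terms.

A \emph{network} $N$ is a finite set of nodes with a set of \emph{facts} $a(\bar u,\bar v)$, where $a\colon n\to m$ is in $S$ and $\bar u,\bar v$ are tuples of $n$ and $m$ nodes. Let $\diag N\colon0\to0$ be a white combination of terms of $S$ expressing the conjunctive query ``the nodes can be given values that make all facts true''. By Lemma~\ref{lem:white}, it is determined up to $\cong$. Call $N$ \emph{consistent} if $\diag N\not\lesssim0_0$.

\begin{lem}\label{lem:choice}
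Let $N$ be consistent, let $a\in S$, and let $\bar u,\bar v$ be tuples of nodes of the right lengths. Then at least one of the networks $N+a(\bar u,\bar v)$ and $N+a^\perp(\bar v,\bar u)$ is consistent.
\end{lem}
\begin{proof}
Let $x$ express the query of $N$ with the values of $\bar v$ as input and those of $\bar u$ as output. Let $x'$ express its converse. Then $\diag{N+a(\bar u,\bar v)}\approx\tr(x\seq a)$. If this network is inconsistent, Lemma~\ref{lem:refute} gives $x\lesssim a^\perp$, and so
\[
\diag N\approx\tr(x\seq x')\lesssim\tr(a^\perp\seq x')\approx\diag{N+a^\perp(\bar v,\bar u)}.
\]
By Lemma~\ref{lem:white}, the last network is consistent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(1)]
Soundness is immediate. Suppose $c\not\lesssim d$. Lemma~\ref{lem:refute} gives $\tr(c\seq d^\perp)\not\lesssim0_0$. Hence the network on distinct nodes $\bar u_0,\bar v_0$ with facts $c(\bar u_0,\bar v_0)$ and $d^\perp(\bar v_0,\bar u_0)$ is consistent. Extend it by two kinds of steps:
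\begin{itemize}
\item given $a,\bar u,\bar v$, add a fact $a(\bar u,\bar v)$ or $a^\perp(\bar v,\bar u)$ as in Lemma~\ref{lem:choice};
\item given a fact $(b\seq b')(\bar u,\bar v)$, add new nodes $\bar w$ and the facts $b(\bar u,\bar w)$ and $b'(\bar w,\bar v)$.
\end{itemize}
The second step preserves $\diag N$ up to $\approx$, so both preserve consistency. Schedule the steps so that each one that becomes available is eventually taken, and let $N_\infty$ be the union. It has two properties.
\begin{itemize}
\item[(a)] Exactly one of $a(\bar u,\bar v)$ and $a^\perp(\bar v,\bar u)$ is in $N_\infty$.
\item[(b)] If $a\in S$ and finitely many facts of $N_\infty$ imply $a(\bar u,\bar v)$ under every interpretation of the boxes, then $a(\bar u,\bar v)\in N_\infty$.
\end{itemize}
Indeed, at least one fact in (a) is present by construction. If (a) or (b) failed, some finite stage $N$ would therefore satisfy $\diag N\preceq\tr(a^\perp\seq a)$. But $\tr(a^\perp\seq a)\lesssim0_0$ by Lemma~\ref{lem:refute}.

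By (b), the facts $1_1(u,v)$ define an equivalence on nodes that respects all facts. Let $X$ be the quotient, and interpret each generator by its facts. We claim that $a(\bar u,\bar v)\in N_\infty$ iff $a$ relates the classes of $\bar u$ and $\bar v$, and argue by induction on the size of $a$. For generators this is the definition. For white constants and $\otimes$ it follows from (b). For $\seq$ it follows from (b) and the second kind of step. In the remaining cases $a^\perp$ has the same size as $a$ and falls under one of the previous cases, so (a) applies. Thus the classes of $\bar u_0,\bar v_0$ are related by $c$ and not by $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(2)]
Let $X=\{p,q\}$, and let $\bar p,\bar q$ be the constant $k$-tuples. Let $\theta$ act on relations of type $k\to k$ by exchanging the pairs $(\bar p,\bar p)$ and $(\bar p,\bar q)$, and fix relations of all other types. Keep the white structure on relations over $X$, and transport the black structure along the order isomorphism $\theta$. Thus a black atom $g$ now denotes $\theta g$, and the black operations are $\theta(\theta a\bullet\theta b)$ and $\theta(\theta a\boxtimes\theta b)$.

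All operations are monotone and both sets of structural laws hold. Every sound axiom of width less than $k$ holds too, as its evaluation is unaffected. But the valid inclusion $0_1\otimes0_{k-1}\leqq0_1\boxtimes0_{k-1}$, of width $k$, fails at $(\bar p,\bar q)$.
\end{proof}

\section{Data Words}\label{sec:words}

This section and the next prove the following result, on which Theorem~\ref{thm:nogo} rests.

\begin{thm}\label{thm:hide}
From a Turing machine $T$ one can compute a relational first-order sentence $\varphi_T$ with the following properties.
\begin{enumerate}
\item If $T$ halts, then $\varphi_T$ has no model.
\item Otherwise, $\varphi_T$ has a countably infinite model whose automorphism group is oligomorphic.
\end{enumerate}
\end{thm}

Our machines are deterministic and have tape cells $\dots,-2,-1,0$. They start on cell $0$ of a blank tape and never move to the right of that cell. Halting is undecidable for such machines. Let $A$ be the finite set of cell contents, each being a tape symbol, possibly paired with a state. Let $\square$ be the blank and $a_0$ the initial content of cell $0$. A function $f\colon A^3\to A$ gives the next content of a cell from those of its left neighbour, itself and its right neighbour; for cell $0$ the last argument is $\square$. At time $i$, all cells to the left of $-i$ are blank.

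\subsection{A rewriting system}

A \emph{data word} is a finite sequence of letters, each carrying a tuple of \emph{names}. The letters are:
\begin{itemize}
\item the \emph{end markers} $\lend$ and $\rend$;
\item the \emph{cells} $u(e)$, for $u\in A$, and the \emph{links} $\ell(e,e')$;
\item the \emph{heads} $r$, $h$ and $q_{st}(d)$, for $s,t\in A$.
\end{itemize}
In the rules below $d,e,e'$ are variables for names, and $\pi$ ranges over the patterns $u(e)$ and $\ell(e,e')$.
\begin{align}
\pi\;r&\to r\;\pi \tag{R1}\\
\lend\;r&\to\lend\;q_{\square\square}(d)&&\text{with $d$ a new name} \tag{R2}\\
q_{st}(d)\;u(e)&\to u'(e)\;\ell(e,d)\;q_{tu}(d)&&\text{where }u'=f(s,t,u) \tag{R3}\\
q_{st}(d)\;\ell(e,e')&\to\ell(e,e')\;q_{st}(d) \tag{R4}\\
q_{st}(d)\;\rend&\to u'(d)\;r\;\rend&&\text{where }u'=f(s,t,\square) \tag{R5}\\
u(e)\;r&\to h&&\text{if $u$ carries a halting state} \tag{R6}\\
\pi\;h\to h,\quad h\;\pi&\to h,\quad\lend\;h\to h,\quad h\;\rend\to h \tag{R7}
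\end{align}
Every left-hand side has the following form.
\begin{itemize}
\item[($*$)] It consists of two letters, exactly one of which is a head. It repeats no variable, does not begin with $\rend$, and does not end with $\lend$.
\end{itemize}
A word is \emph{reachable} if it is obtained from $w_0=\lend\,a_0(e_0)\,r\,\rend$ by finitely many rewrites of factors.

\begin{lem}\label{lem:shape}
In a reachable word, the two names of each link are distinct. If $T$ halts, the one-letter word $h$ is reachable. If $T$ does not halt, every reachable word begins with $\lend$, ends with $\rend$, and has exactly one head, which is not $h$. In this case there are distinct names $e_0,\dots,e_i$ such that its remaining letters are
\begin{itemize}
\item one cell carrying $e_j$, for each $j\leq i$;
\item one link $\ell(e_j,e_{j'})$, for each $j<j'\leq i$;
\item if the head is $q_{st}(d)$, at most one link $\ell(e_j,d)$ for each $j\leq i$, where $d$ is a further name.
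\end{itemize}
\end{lem}
\begin{proof}
Until (R6) is used, rewriting proceeds in rounds. Suppose that round $i$ begins with the head $r$ next to $\rend$, with cells named $e_0,\dots,e_i$ spelling the tape from $-i$ to $0$ at time $i$, and with one link for each pair of these names. This holds for $w_0$ and $i=0$.

The head $r$ moves left across all cells and links, and (R2) introduces a new name $d$. The head $q$ then moves right, remembering the last two contents it has read. On reading tape position $j+1$ it writes the next content of position $j$, and leaves behind a link to $d$. Finally (R5) appends the next content of position $0$, under the name $e_{i+1}=d$. This restores the hypothesis for $i+1$, and all intermediate words have the stated shape.

Rule (R6) becomes applicable in some round iff $T$ halts. After it, (R7) erases every other letter.
\end{proof}

\subsection{The sentence}

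The signature of $\varphi_T$ has a binary symbol $<$ and, for each letter $\alpha$ carrying $p$ names, a relation symbol $\alpha$ of arity $p+2$. Regard names as first-order variables. For a word $w=\alpha_1(\bar d_1)\cdots\alpha_n(\bar d_n)$, put
\[
[w](z_0,z_n)\;=\;\exists z_1\dots z_{n-1}\ \bigwedge_{j=1}^n\alpha_j(\bar d_j,z_{j-1},z_j).
\]
A \emph{match} of $w$ in a structure is an assignment, not necessarily injective, to the names of $w$ and to $z_0,\dots,z_n$ that satisfies these $n$ atoms. The sentence $\varphi_T$ says:
\begin{itemize}
\item[(S1)] $<$ is a strict linear order with no greatest element;
\item[(S2)] the word $h$ has a match, and $w_0$ has none;
\item[(S3)] for each rule $L\to L'$, the implication $[L'](x,y)\Rightarrow[L](x,y)$ holds for all values of $x,y$ and of the name variables, provided that $e\neq e'$ if $L$ contains $\ell(e,e')$.
\end{itemize}
Note that the implications run against the direction of rewriting.

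\begin{proof}[Proof of Theorem~\ref{thm:hide}(1)]
Take a derivation $w_0\to\dots\to w_n=h$, and suppose that $\varphi_T$ has a model. By (S1) the model is infinite, so we can give distinct values to all names in the derivation. The provisos in (S3) then hold by Lemma~\ref{lem:shape}. Hence $[w_{j+1}](x,y)$ implies $[w_j](x,y)$ for all $j<n$. This contradicts (S2).
\end{proof}

\section{Oligomorphic Models}\label{sec:models}

Throughout this section $T$ does not halt. We follow the method of Cherlin, Shelah and Shi~\cite{CSS99}: take an existentially closed structure omitting given configurations, and count its existential types.

Let $\mathcal K$ be the class of structures in which $<$ is a strict linear order, no tuple in $\ell$ has equal first and second entries, and no reachable word has a match. This class is non-empty and is defined by a set $\Theta$ of universal sentences. It therefore has a countable \emph{existentially closed} member $M$~\cite[\S8.2]{Hod93}. This means that an existential formula with parameters in $M$ holds in $M$ whenever it holds in some extension of $M$ belonging to $\mathcal K$.

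\subsection{Part I: satisfying the sentence}

\begin{lem}\label{lem:model}
$M$ is a model of $\varphi_T$.
\end{lem}
\begin{proof}
Extend $M$ by two new points at the top of the order and one tuple of $h$ on them. No reachable word contains $h$, so the extension is in $\mathcal K$. By existential closure, $M$ has no greatest element and $h$ has a match in $M$. Since $w_0$ is reachable, it has no match. This gives (S1) and (S2).

For (S3), take a rule $L\to L'$ with $L=\alpha\,\beta$. Fix values in $M$ for $x,y$ and the name variables that satisfy $[L'](x,y)$ and the proviso. Form $M^+$ by adding a new greatest point $z$ and the two tuples
\[
\alpha(\bar d,x,z),\qquad\beta(\bar d',z,y),
\]
where $\bar d,\bar d'$ are the values of the variables in $L$. Then $[L](x,y)$ holds in $M^+$, so it suffices to show $M^+\in\mathcal K$. The condition on $\ell$ holds by the proviso.

Suppose a reachable word $w$ of length $n$ has a match in $M^+$. The match must use $z$. No name is sent to $z$, because $z$ occurs in no name position of a tuple. The variables $z_0$ and $z_n$ are not sent to $z$ either: $w$ begins with $\lend$ and ends with $\rend$, whereas $\beta\neq\lend$ and $\alpha\neq\rend$ by ($*$). So some inner $z_j$ is sent to $z$. Letters $j$ and $j+1$ of $w$ are then $\alpha$ and $\beta$, and their atoms are sent to the two new tuples. There is only one such $j$, since $L$ contains a head and $w$ has only one. All other atoms of $w$ are therefore matched in $M$.

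As $L$ repeats no variable, the rule applies to this factor of $w$, giving a reachable word $w'$. Replace the two atoms by the witnesses of $[L'](x,y)$ in $M$; for (R2), send the new name to the chosen value of $d$. This is a match of $w'$ in $M$, a contradiction.
\end{proof}

\subsection{Part II: counting orbits}

The \emph{existential type} of a tuple in $M$ is the set of parameter-free existential formulas that it satisfies. The next lemma is where the links are used.

\begin{lem}\label{lem:types}
For each $m$, the $m$-tuples of $M$ have only finitely many existential types.
\end{lem}
\begin{proof}
Put $B=3+2m+\binom m2$. Up to equivalence, there are finitely many existential formulas with free variables $x_1,\dots,x_m$ and at most $4B$ quantifiers. Suppose that $\bar a$ and $\bar b$ agree on all of them. We show that they have the same existential type.

The two tuples satisfy the same quantifier-free formulas. We can thus take a copy $M'$ of $M$ in which the copy of $\bar b$ is $\bar a$, and such that $C=M\cap M'$ is the set of entries of $\bar a$. Let $N=M\cup M'$. Interpret each letter by the union of its relations in $M$ and $M'$, and $<$ by any linear order extending the two given ones. Both $M$ and $M'$ are substructures of $N$.

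We claim that $N\in\mathcal K$. Suppose that a reachable word $w$ has a match in $N$, and let $e_0,\dots,e_i$ be as in Lemma~\ref{lem:shape}. Any two of these names occur together in a link. So their values are pairwise distinct, and they all lie in $M$ or all lie in $M'$. By symmetry, assume that they lie in $M$.

Let $Z$ be the set of variables sent to $M'\setminus C$, and call an atom of $w$ \emph{exposed} if it contains a variable of $Z$. An exposed atom is matched in $M'$, so every $e_j$ in it is sent to $C$. At most $m$ of the $e_j$ are sent to $C$. By Lemma~\ref{lem:shape}, the exposed atoms are therefore among
\begin{itemize}
\item the two end markers and the head;
\item at most $m$ cells and at most $\binom m2$ links $\ell(e_j,e_{j'})$;
\item at most $m$ links $\ell(e_j,d)$.
\end{itemize}
There are at most $B$ of them. Each has at most four variables, so $|Z|\leq4B$.

Take the conjunction of the exposed atoms and quantify $Z$ existentially. The remaining variables have values in $C$, so this is a formula with at most $4B$ quantifiers that holds of $\bar a$ in $M'$. It thus holds of $\bar b$ in $M$, and hence of $\bar a$ in $M$. Reassigning $Z$ to witnesses in $M$ gives a match of $w$ in $M$. This contradiction proves the claim.

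An existential formula true of $\bar b$ in $M$ is true of $\bar a$ in $M'$, hence in $N$, and hence in $M$ by existential closure. The converse follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hide}(2)]
By Lemma~\ref{lem:model}, $M$ is a countably infinite model of $\varphi_T$. By Lemma~\ref{lem:types}, it remains to show that tuples of the same existential type lie in the same orbit.

First, no existential type in $M$ is properly contained in another. Suppose that an existential formula $\psi$ fails for $\bar a$. By existential closure, $\Theta$, the diagram of $M$ and $\psi(\bar a)$ are jointly inconsistent. Compactness gives an existential formula $\chi$, true of $\bar a$, with $\Theta\vdash\forall\bar x\,\neg(\chi\wedge\psi)$. So $\psi$ fails for every tuple whose type contains that of $\bar a$.

The types of $m$-tuples are thus finite in number and pairwise incomparable. Each of them therefore contains a formula, a finite conjunction, that belongs to no other. Let $\bar a,\bar b$ have the same type, let $a'\in M$, and let $\chi(\bar x,y)$ be such a formula for the type of $\bar aa'$. Then $\exists y\,\chi$ holds of $\bar b$, and any witness $b'$ gives a tuple $\bar bb'$ of the same type as $\bar aa'$. Back and forth now yields an automorphism sending $\bar a$ to $\bar b$.
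\end{proof}

\section{Back to Tarski and Monk}\label{sec:back}

\subsection{From sentences to binary relations}

The following translation is a variant of Tarski's use of projections~\cite{TG87}. We use tuples of one fixed length, because this preserves oligomorphy.

\begin{lem}\label{lem:translate}
From a Turing machine $T$ one can compute an expression $E_T$ of $\CR$ with the following properties. If $T$ halts, then $E_T=\bot$ is valid. Otherwise, this equation fails in an interpretation on a countably infinite set whose relations are invariant under an oligomorphic group.
\end{lem}
\begin{proof}
Let the variables of $\varphi_T$ be among $x_1,\dots,x_v$, where $v\geq4$. Take $\CR$ symbols $p_1,\dots,p_v$, and one symbol $P$ for each relation symbol $P$ of $\varphi_T$. Put $Q_{ij}=p_i\seq p_j^\dagger$ and $C_i=\bigcap_{j\neq i}Q_{jj}$, and consider the inclusions
\begin{equation}\label{eq:proj}
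p_i^\dagger\seq p_i\leq\id,\qquad\id\leq Q_{ii},\qquad\top\seq p_i\leq\top\seq p_j,\qquad\top\leq C_i\seq Q_{ii}.
\end{equation}
Translate formulas by sending $\wedge$ and $\neg$ to intersection and complement, and by
\[
P(x_{i_1},\dots,x_{i_n})^*=\Bigl(\bigcap_{j\leq n}Q_{i_jj}\Bigr)\seq P\seq\top,\qquad
(x_i=x_j)^*=(Q_{ij}\cap\id)\seq\top,\qquad
(\exists x_i\,\psi)^*=C_i\seq\psi^*.
\]
Let $D$ be the union of the expressions $F\cap\overline G$ over the inclusions $F\leq G$ in \eqref{eq:proj}. Put $E_T=\varphi_T^*\cap\overline{\top\seq D\seq\top}$.

Suppose that \eqref{eq:proj} holds on a non-empty set $U$. The first three conditions make the $p_i$ total functions with a common range $V$. The fourth allows one coordinate of $(p_1t,\dots,p_vt)$ to be changed to any element of $V$, so every tuple of $V^v$ has this form. Interpret an $n$-ary symbol $P$ on $V$ by the tuples $(p_1t,\dots,p_nt)$ with $t$ in the domain of the binary relation $P$. By induction, $\psi^*$ denotes
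\[
\{t\in U\mid V\models\psi[p_1t,\dots,p_vt]\}\times U.
\]
If $E_T$ is non-empty, then \eqref{eq:proj} holds and $V\models\varphi_T$. By Theorem~\ref{thm:hide}, this cannot happen when $T$ halts.

If $T$ does not halt, take the model $M$ of Theorem~\ref{thm:hide}. Let $U=M^v$ and $p_i(\bar a)=(a_i,\dots,a_i)$. Interpret $P$ as the identity relation on those tuples whose first $n$ entries satisfy $P$ in $M$. Then \eqref{eq:proj} holds and $V$ is isomorphic to $M$, so $E_T$ denotes $U\times U$. All these relations are invariant under the coordinatewise action of $\mathrm{Aut}(M)$. This action is oligomorphic, since its orbits on $U^m$ are the orbits on $M^{vm}$.
\end{proof}

\subsection{A negative answer to the finitization problem}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
Let $W$ be the set of machines $T$ such that $E_T=\bot$ fails in some finite model of $\Gamma$. Since $\Gamma$ and the signature are finite, $W$ is recursively enumerable.

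Suppose that $T$ does not halt. Transport the interpretation of Lemma~\ref{lem:translate}, with its oligomorphic group $G$, to the base set $X$ of the calculus. If $F$ is an operation and $R_1,\dots,R_n$ are $G$-invariant, then for every $g\in G$
\[
g\,F(R_1,\dots,R_n)=F(gR_1,\dots,gR_n)=F(R_1,\dots,R_n).
\]
So the $G$-invariant relations form a subalgebra. It is finite, because its elements are unions of orbits. It satisfies $\Gamma$, because universal sentences pass to subalgebras. It also contains the relations that refute $E_T=\bot$. Hence $T\in W$.

The set of non-halting machines is not recursively enumerable, so $W$ also contains a machine $T$ that halts. For this machine $E_T=\bot$ is valid and fails in a finite model of $\Gamma$.
\end{proof}

\begin{cor}\label{cor:finitization}
Expand the full algebras of binary relations, on all sets, by finitely many permutation-invariant operations. The variety they generate is not finitely axiomatisable. The same holds for the full cylindric set algebras of any finite dimension $n\geq3$.
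\end{cor}
\begin{proof}
By compactness, a finitely axiomatisable variety has a finite equational basis, so the first claim follows from Theorem~\ref{thm:nogo}. For the second, identify binary relations with the $n$-ary relations that depend only on their first two coordinates. On these, the operations of $\CR$ are given by cylindric terms~\cite[\S5.3]{HMT85}. Cylindrifying each variable along the other coordinates, we translate $E_T=\bot$ effectively into a cylindric equation. It is valid if $T$ halts, and otherwise fails for relations invariant under an oligomorphic group. The proof of Theorem~\ref{thm:nogo} now applies unchanged.
\end{proof}

\subsection{The role of monoidal syntax}

Following~\cite{BDHS26}, encode an expression $E$ of $\CR$ as a term $\mathcal E(E)\colon1\to1$ with the same meaning. Symbols and composition are kept, $\id$ becomes $1_1$, and $\top$ becomes $\bang\seq\cobang$. Intersection, converse and complement become
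\[
\Delta\seq(a\otimes b)\seq\nabla,\qquad
a^\dagger=(\eta_1\otimes1_1)\seq(1_1\otimes a\otimes1_1)\seq(1_1\otimes\varepsilon_1),\qquad
(a^\perp)^\dagger,
\]
and $\cup$ and $\bot$ are obtained by De Morgan duality. All these terms have width at most $3$. Theorem~\ref{thm:finite} therefore gives:

\begin{cor}
An inclusion $E\leq F$ of $\CR$ is valid iff $\mathcal E(E)\lesssim_3\mathcal E(F)$.
\end{cor}

Here the axioms have width at most $6$, but the diagrams to which they are applied may be much wider. View a derivation as a chain of terms, each obtained from the previous one by applying an axiom or a structural law in a context. Its \emph{width} is the largest width of these terms.

\begin{cor}\label{cor:width}
There is no computable function $g$ such that, whenever $E=\bot$ is valid in $\CR$, the inclusion $\mathcal E(E)\leq\mathcal E(\bot)$ has a derivation of width at most $g(|E|)$. This holds both for $\lesssim_3$ and for the system of~\cite{BDHS26}.
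\end{cor}
\begin{proof}
For $w\geq3$, consider the logical calculus whose sorts are the types $n\to m$ with $n,m\leq w$. Give it the constants and operations of $\NPR$ between these sorts, the operation $(\cdot)^\perp$, and the operations of $\CR$ on the sort $1\to1$. Let $\Gamma_w$ state that:
\begin{itemize}
\item $\leq$ is a partial order for which $\seq,\otimes,\bullet,\boxtimes$ are monotone, and $\bot$ is least in its sort;
\item the axioms and structural laws of width at most $w$ hold, where those about a generator and its dual are stated for a variable $x$ and $x^\perp$;
\item $(\cdot)^\perp$ obeys the equations defining it on terms, and the operations of $\CR$ equal their encodings.
\end{itemize}
This set is finite, sound and computable from $w$. A derivation of width at most $w$ shows that $E=\bot$ holds in all its models. If $g$ existed, we could assume $g\geq3$. By the proof of Theorem~\ref{thm:nogo}, a machine $T$ would then fail to halt iff $E_T=\bot$ fails in a finite model of $\Gamma_{g(|E_T|)}$. This condition is recursively enumerable, a contradiction.
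\end{proof}

\section{Concluding Remarks}

The calculus of relations is finitely axiomatisable modulo the laws of symmetric monoidal categories, and no logical extension by finitary relations makes it finitely axiomatisable outright. In this precise sense, the change of syntax proposed in~\cite{BDHS26} achieves something that new operations cannot.

Bonchi, Di Giorgio and Trotta~\cite{BDT24} give a shorter presentation of first-order bicategories, as cartesian bicategories with Boolean homsets and a law for maps. Their conditions concern all arities. Graph calculi for relations with complement appear in~\cite{FVVV10}. What Theorem~\ref{thm:finite} adds is a bound on the width of every non-structural axiom, depending only on the width of the conclusion.

Hirsch and Hodkinson~\cite{HH01} proved that representability of finite relation algebras is undecidable. Our reduction is in the same spirit, but its additional requirement of oligomorphic symmetry is what gives access to arbitrary logical operations. That valid equations can need arbitrarily many variables in their proofs is known from~\cite{HHM02}; Corollary~\ref{cor:width} is a quantitative analogue for diagrams. Omitting configurations with complete Gaifman graphs goes back to Henson~\cite{Hen72}, and was used to encode hard problems in $\omega$-categorical structures by Bodirsky and Grohe~\cite{BG08}. Lemma~\ref{lem:types} is closely related to the regular families of Hubi\v{c}ka and Ne\v{s}et\v{r}il~\cite{HN19}.

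\subsection{Future Work}

\paragraph{The exact width}
Theorem~\ref{thm:finite} leaves a gap between $k$ and $2k$. We have not determined the optimal value, nor tried to make $\mathbb A_k$ irredundant.

\paragraph{Boundedly many variables}
Our argument needs the finite models of the axioms to be enumerable. It does not decide whether some logical expansion of the algebras of binary relations has an infinite equational basis using only finitely many variables.

\end{document}
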